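\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\id}{{\bf 1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ddc}{{\rm dd}^c}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\wt}{wt}
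\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}

\title[A K-stable threefold with unbounded K-energy]{Entropy versus Energy: a K-Stable Threefold\\ whose Mabuchi Functional is Unbounded Below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15, 32Q26, 32W20, 14M25}

\begin{document}

\begin{abstract}
We construct a smooth polarized threefold without holomorphic vector fields which is K-stable, and whose Mabuchi K-energy tends to $-\infty$ along a smooth geodesic ray. We also give an explicit K-semistable rational surface whose K-energy is unbounded below. Thus the semistable form of the Yau--Tian--Donaldson conjecture fails in dimension two, and in dimension three it fails even if one assumes K-stability. The proofs rest on a criterion for the K-stability of toric fibrations over a curve which covers all test configurations, equivariant or not. We also answer a question of Di Nezza, Trapani and Trusiani on finite entropy under perturbation of the cohomology class.
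\end{abstract}

\maketitle

\section{Introduction}

The existence of canonical K\"ahler metrics is decided by a competition between entropy and energy.

Let $(X,L)$ be a polarized projective manifold of dimension $n$, let $\omega\in c_1(L)$ be a K\"ahler form and set $V=L^n$. The Mabuchi K-energy of a K\"ahler potential $\varphi$ is
\[
\cM(\varphi)=\Ent\big(V^{-1}\omega_\varphi^n,V^{-1}\omega^n\big)+\bar S E(\varphi)-nE_{\Ric(\omega)}(\varphi),\qquad \omega_\varphi=\omega+\ddc\varphi .
\]
Here $\Ent(\mu,\nu)=\int\log({\rm d}\mu/{\rm d}\nu)\,{\rm d}\mu$, $\bar S$ is the mean scalar curvature, and the last two terms are Monge--Amp\`ere energies. A K\"ahler metric of constant scalar curvature (cscK) minimizes $\cM$ \cite{BB17}, and such a metric exists when $\cM$ is coercive \cite{CC21}. This is what motivates the comparisons between entropy and energy in \cite{DGL21,DTT24}. The basic problem is to tell from algebraic geometry when the entropy dominates the energy terms.

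The Yau--Tian--Donaldson conjecture \cite{Don02,Tian97} proposes that it suffices to look at the sign of the Donaldson--Futaki invariant $\DF$ of test configurations. If $\cM$ is bounded below, then $(X,L)$ is K-semistable, that is, $\DF\geq0$ (see \cite{BHJ19} and the references there). The converse is the semistable form of the conjecture. It was proved by Li \cite{Li17} for $L=-K_X$. At the other end, \emph{uniform} K-stability has recently been shown to be equivalent to coercivity, by work of Trusiani; see the appendix of \cite{FHX26} for a singular version.

The need for some uniformity was suggested by Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman \cite{ACGT08}. They found ruled manifolds on which canonical metrics are obstructed by an irrational double root of a polynomial $F\geq0$. Hattori \cite{Hat21} separated K-stability from uniform K-stability for singular spaces and pairs. To our recollection, a K-polystable fivefold with no cscK metric, based on the mechanism of \cite{ACGT08}, was announced by J.~Liu in 2026. We could not consult that work, and we claim no priority for the failure of the existence statement as such. That mechanism does not give an unbounded K-energy: on the metrics of the Calabi ansatz, $\cM$ is bounded below because $\log F$ is integrable.

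We prove that K-stability does not even imply a lower bound.

\begin{bigthm}[Theorem \ref{thm:threefold}]\label{A}
There is a smooth polarized threefold $(X,L)$ with $H^0(X,TX)=0$ such that:
\begin{itemize}
\item[$(i)$] every non-trivial normal ample test configuration of $(X,L)$, of any exponent, has $\DF>0$;
\item[$(ii)$] there is a smooth geodesic ray of K\"ahler potentials $(\varphi_t)_{t\geq0}$ with $\cM(\varphi_t)\sim-c\log t$ as $t\to+\infty$, for some $c>0$.
\end{itemize}
In particular, $c_1(L)$ contains no cscK metric.
\end{bigthm}

The semistable conjecture already fails in the lowest possible dimension.

\begin{bigthm}[Theorem \ref{thm:surface}]\label{B}
There is a smooth polarized rational surface which is K-semistable and whose K-energy is unbounded below.
\end{bigthm}

The surface, and an \'etale double cover of the threefold, are fibrations over a curve whose general fibre is toric with polytope $P$. Such a fibration carries a linear functional $\cL$ on the convex functions on $P$, analogous to Donaldson's \cite{Don02}. We show in Theorem \ref{thm:criterion} that, when $\bar S=0$, the functional $\cL$ controls \emph{all} test configurations. The multiple components of the singular fibres give enough freedom to make $\cL$ non-negative on convex functions, and zero on a convex function whose Hessian is non-zero on an open strip. Along the associated ray the linear growth of entropy and energy cancels, and a negative logarithmic term remains. For Theorem \ref{A} we give the strip an irrational direction, so that no test configuration detects it. Degenerate strips of this kind appear in the conjectural description of unstable toric varieties in \cite{Don02,Sze08}.

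We end the paper with a short example (Example \ref{ex:entropy}) showing that finite entropy in a class $\{\theta\}$ does not imply finite entropy in $\{\theta+\vep\omega\}$. This answers the question raised in \cite{DTT24}.

\section{Preliminaries}

We use $\ddc=\frac{\rm i}{2\pi}\partial\bar\partial$, and we allow $L$ to be an ample $\Q$-line bundle; our statements are unaffected by passing to a multiple. We write $\{a\}=a-\lfloor a\rfloor$ and $a_+=\max(a,0)$. A sum over $u\in kP$ runs over lattice points.

\subsection{Test configurations and filtrations}\label{sec:tc}

We recall some facts from \cite[Sections 2, 3, 7 and 8]{BHJ17}. Set $R_k=H^0(X,kL)$ and $R=\bigoplus_kR_k$. After replacing $L$ by a multiple, an ample test configuration $(\cX,\cA)$ is encoded by a decreasing multiplicative $\Z$-filtration $\cF^\lambda R_k$. For $s\in R_k\setminus\{0\}$ put $\cF(s)=\max\{\lambda\colon s\in\cF^\lambda R_k\}$. Then $|\cF(s)|\leq Ck$. The graded ring $\gr R$ embeds in the section ring of the central fibre $\cX_0$, which has pure dimension $n$, and the two rings agree in large degree. The total weight satisfies
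\[
\wt(k):=\sum_\lambda\lambda\dim\gr^\lambda R_k=b_0k^{n+1}+b_1k^n+O(k^{n-1}).
\]
All our examples have $K_X\cdot L^{n-1}=0$, that is, $\bar S=0$. In this case
\begin{equation}\label{eq:DF}
\DF(\cX,\cA)=-2\,n!\,V^{-1}b_1 .
\end{equation}
This number is unchanged by a \emph{shift} $\cF(s)\mapsto\cF(s)+ck$, $c\in\Z$.

If $\cX$ is normal and $\bar S=0$, the non-Archimedean Mabuchi functional is the intersection number
\[
M^{\rm NA}=V^{-1}\big(K_{\bar\cX/\PP^1}+\cX_{0,\rm red}-\cX_0\big)\cdot\bar\cA^n
\]
on the natural compactification. One has $M^{\rm NA}\leq\DF$, with equality exactly when $\cX_0$ is reduced. A normalized base change of order $d$ multiplies $M^{\rm NA}$ by $d$, and it makes $\cX_0$ reduced when $d$ is sufficiently divisible. Hence on a K-semistable manifold $M^{\rm NA}\geq0$, and a normal test configuration with $\DF=0$ has reduced central fibre.

\subsection{Toric fibrations over a curve}\label{sec:fib}

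The following is a special case of the description of complexity-one torus actions in \cite{AH06,IS11}.

Let $r\in\{1,2\}$ and $n=r+1$. Let $P=\prod_{i=1}^r[-a_i,a_i]$ with $a_i$ positive integers. It is the polytope of a polarization of $Y=(\PP^1)^r$. We denote by $w=(w_i)$ the coordinates on the torus $T=(\C^*)^r\subset Y$.

A concave rational piecewise affine function $\Psi$ on $P$ is \emph{regular} if the normal fan of
\[
P_\Psi=\{(z,s)\in P\times\R\colon s\geq-\Psi(z)\}
\]
is smooth. The corresponding toric manifold is projective over $\C$ and equals $Y\times\C^*$ over $\C^*$. The polyhedron $P_\Psi$ defines a relatively ample $\Q$-divisor on it.

Let $C$ be a compact Riemann surface of genus $g$, with function field $K$. Let $\Sigma\subset C$ be a finite set, and let $\Psi_q$, $q\in\Sigma$, be regular functions such that
\[
\ell:=\sum_{q\in\Sigma}\Psi_q>0\quad\text{on }P .
\]
Using a local coordinate at each $q$, we glue the toric manifolds above to $Y\times(C\setminus\Sigma)$. This gives a compact manifold $\pi\colon X\to C$ with a $T$-action and a $\pi$-ample $\Q$-line bundle $L$. For $k$ sufficiently divisible, $\pi_*(kL)$ is the direct sum of the line bundles of the divisors $\sum_q\lfloor k\Psi_q(u/k)\rfloor q$, $u\in kP$. These are ample for large $k$, so $L$ is ample. Moreover
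\[
R_k=\bigoplus_{u\in kP}R_{k,u}\,w^u,\qquad R_{k,u}=H^0\Big(C,\sum_q\lfloor k\Psi_q(u/k)\rfloor q\Big)\subset K .
\]
Replacing $L$ by $eL$ replaces $(P,\Psi_q)$ by $(eP,e\Psi_q(\cdot/e))$. When convenient, we may therefore assume that $L$ is a line bundle and that the affine pieces of the $\Psi_q$ have integral constant terms.

For $v\in\Q^m$ let $\beta(v)=1/b$, where $b$ is the least positive integer with $bv\in\Z^m$. Set $\beta(v)=0$ for $v\in\R^m\setminus\Q^m$. We define
\begin{equation}\label{eq:L}
\rho=2-2g-\sum_{q\in\Sigma}\big(1-\beta(\nabla\Psi_q)\big),\qquad
\cL(f)=\int_{\partial P}f\ell+\int_Pf\rho .
\end{equation}
The boundary carries the length measure if $r=2$ and the counting measure if $r=1$.

For large $k$, Riemann--Roch gives $\dim R_{k,u}=k\ell(u/k)-\sum_q\{k\Psi_q(u/k)\}+1-g$. Where $\Psi_q$ is affine, the function $u\mapsto\{k\Psi_q(u/k)\}$ is periodic with mean $\frac12(1-\beta(\nabla\Psi_q))$. The trapezoidal rule then shows that, for smooth $f$,
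\begin{equation}\label{eq:RR}
\sum_{u\in kP}f(u/k)\dim R_{k,u}=k^n\int_Pf\ell+\frac{k^{n-1}}2\cL(f)+o(k^{n-1}).
\end{equation}
In particular, $\bar S=0$ if and only if $\cL(1)=0$.

\subsection{Lattice sums}

We need two estimates of the same kind for functions which are not piecewise smooth. Recall that a bounded upper semi-continuous (usc) concave function on a polytope is continuous.

\begin{Lemma}\label{lem:trap}
Let $I=J^2$, where $J\geq0$ is continuous and concave on $P$. Then
\[
\sum_{u\in kP}I(u/k)=k^r\int_PI+\frac{k^{r-1}}2\int_{\partial P}I+o(k^{r-1}).
\]
\end{Lemma}

\begin{proof}
Summing over one variable at a time, it suffices to prove the formula on the segments of $P$ parallel to an axis, with a uniform error $o(1)$. At distance at least $\vep$ from the ends of such a segment, $I'$ has total variation at most $C_\vep$. This part contributes an error $O(C_\vep/k)$. Near each end, the error is bounded by the total variation of $I$ there. Since $I$ is unimodal, this is at most twice its oscillation, which tends to $0$ uniformly with $\vep$.
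\end{proof}

\begin{Lemma}\label{lem:round}
Let $\Phi$ be a bounded concave function on a convex body $Q\subset\R^m$. Then
\[
\liminf_{k\to\infty}k^{-m}\sum_{p\in kQ}\{k\Phi(p/k)\}\geq\frac12\int_Q\big(1-\beta(\nabla\Phi)\big).
\]
\end{Lemma}

\begin{proof}
For $v\in\R^m$, let $\mu_M(v)$ be the infimum over $c\in\R$ of the mean of $\{c+\langle v,p\rangle\}$ over $p\in\{1,\dots,M\}^m$. The values $\langle v,p\rangle$ equidistribute in the closed subgroup of $\R/\Z$ that they generate. Hence $\liminf_{M}\mu_M(v)\geq\frac12(1-\beta(v))$.

Fix $M$ and divide $\Z^m$ into cubes of side $M$. Let $z$ be an interior point where $\Phi$ is differentiable. Supergradients at nearby points tend to $\nabla\Phi(z)$. So on the cube containing $\lfloor kz\rfloor$ we have $k\Phi(p/k)=c_k+\langle\nabla\Phi(z),p\rangle+o(1)$ for some constant $c_k$. The fractional part is lower semi-continuous on the compact group $\R/\Z$. Therefore the lower limit of the mean of $\{k\Phi(p/k)\}$ over this cube is at least $\mu_M(\nabla\Phi(z))$. We conclude by Fatou's lemma, first in $k$ and then in $M$.
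\end{proof}

\section{K-stability}

In this section $(X,L)$ is a fibration as in Section \ref{sec:fib}.

\begin{Theorem}\label{thm:criterion}
Assume that $\cL(f)\geq0$ for every continuous convex function $f$ on $P$. Then $(X,L)$ is K-semistable. Assume moreover that:
\begin{itemize}
\item[$(a)$] every continuous convex $f$ with $\cL(f)=0$ and $\nabla f\in\Z^r$ almost everywhere is affine;
\item[$(b)$] for each $i\leq r$, one of the $\Psi_q$ equals $\min(0,c_i-z_i)$ with $|c_i|<a_i$.
\end{itemize}
Then every normal ample test configuration with $\DF=0$ is the product configuration of a one-parameter subgroup $\zeta\in\Z^r$ of $T$. More precisely, up to a shift, its filtration is
\[
\cF\Big(\sum_us_uw^u\Big)=\min\{\langle\zeta,u\rangle\colon s_u\neq0\}.
\]
\end{Theorem}

The hypotheses are preserved when $L$ is replaced by a multiple. The first one implies that $\cL$ vanishes on affine functions, so that \eqref{eq:DF} applies.

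As in \cite{CS19}, we replace a filtration by its initial filtration for the torus action, and as in \cite{Sze15,WN12} we attach concave functions to it. The initial filtration need not be finitely generated. The point is to bound its total weight to second order.

\subsection{An upper bound for the total weight}

Let $\cF$ be the filtration of an ample test configuration, shifted so that $\cF^kR_k=R_k$. Fix a total order $\prec$ on $\Z^r$ compatible with addition. For a non-zero $s=\sum s_uw^u$ with $s_u\in K$, let $\ini(s)$ be the least $u$ with $s_u\neq0$. Set
\[
W_{k,u,\lambda}=\big\{s_u\colon s\in\cF^\lambda R_k,\ s_{u'}=0\text{ for }u'\prec u\big\}\subset R_{k,u}.
\]
These spaces are multiplicative in $(k,u,\lambda)$, and $\dim\cF^\lambda R_k=\sum_u\dim W_{k,u,\lambda}$. In particular
\begin{equation}\label{eq:wt}
\wt(k)=\sum_{u\in kP}\sum_{\lambda\geq1}\dim W_{k,u,\lambda}.
\end{equation}

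Let $\Gamma$ be the semigroup of all $(k,u,\lambda)$ with $k\geq1$, $\lambda\geq0$ and $W_{k,u,\lambda}\neq0$. The closure of the set of points $(u,\lambda)/k$ is a convex body
\[
Q=\{(z,t)\colon z\in P,\ 0\leq t\leq G(z)\},
\]
where $G\geq1$ is concave and usc, hence continuous.

Let $\phi$ be a superadditive function on $\Gamma$ with $|\phi|\leq Ck$. At each rational interior point $p$ of $Q$, the ratio $\phi(k,kp)/k$ increases to a limit as $k$ becomes divisible. This limit is concave in $p$. We extend it to the interior by continuity and to $\partial Q$ by radial limits. The result is a usc concave function $\hat\phi$, the \emph{envelope} of $\phi$. It satisfies $\phi(k,p)\leq k\hat\phi(p/k)$ on $\Gamma$, and it depends additively on $\phi$.

For $(k,u,\lambda)\in\Gamma$, let $D_{k,u,\lambda}$ be the smallest divisor $D$ on $C$ with $W_{k,u,\lambda}\subset H^0(C,D)$. These divisors are superadditive, have non-negative degree, and are bounded above by $\sum_qk\Psi_q(u/k)q$. Let $\Phi_q$ be the envelope of the coefficient at $q\in\Sigma$, and let $\Phi_0$ be the envelope of the degree of the part outside $\Sigma$. Then
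\[
d:=\Phi_0+\sum_{q\in\Sigma}\Phi_q\geq0
\]
is the envelope of the degree. All these functions are non-increasing in $t$. For $t\leq1$ we have $\Phi_0=0$, $\Phi_q=\Psi_q$ and $d=\ell$. By concavity, $d>0$ in the interior of $Q$.

\begin{Lemma}\label{lem:b0}
We have $b_0=\int_Qd$.
\end{Lemma}

\begin{proof}
Non-zero finite-dimensional subspaces of $K$ satisfy $\dim WW'\geq\dim W+\dim W'-1$, as one sees from orders of vanishing at a point. Thus $\dim W_{k,u,\lambda}-1$ is superadditive. Its envelope $d'$ satisfies $d'\leq d$, because $h^0(D)\leq\deg D+1$.

Let $p$ be a rational interior point of $Q$. It is a proper convex combination of the origin and another rational interior point. Hence, for $k$ sufficiently divisible, $W=W_{k,kp}$ contains $hR_{k',0}$ with $h\in K^*$ and $k'$ large. The linear system $W$ therefore maps $C$ birationally onto a curve of degree $\deg D_{k,kp}$. It follows that $\dim W^j=j\deg D_{k,kp}+O(1)$, and so $d'(p)\geq d(p)$. Thus $d'=d$.

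The set of $(k,u,\lambda,j)$ with $(k,u,\lambda)\in\Gamma$ and $0\leq j<\dim W_{k,u,\lambda}$ is a semigroup which generates $\Z^{r+3}$. Its Newton--Okounkov body is $\{(p,y)\colon p\in Q,\ 0\leq y\leq d(p)\}$. The number of its elements of level $k$, divided by $k^{n+1}$, tends to the volume of this body \cite{KK12}. By \eqref{eq:wt} this number is $\wt(k)+\dim R_k$.
\end{proof}

\begin{Proposition}\label{prop:b1}
We have $2b_1\leq\cL(G)$. If equality holds, then $d(z,t)=\ell(z)$ on $Q$ and $\nabla G\in\Z^r$ almost everywhere.
\end{Proposition}

\begin{proof}
Every divisor on $C$ satisfies $h^0(D)\leq\max(g,\deg D+1-g)$. The coefficients of $D_{k,p}$ are integers. So for a lattice point $p=(u,\lambda)\in kQ$ we get
\begin{equation}\label{eq:dimW}
\dim W_{k,p}\leq kd(p/k)-\sum_{q\in\Sigma}\{k\Phi_q(p/k)\}+1-g,
\end{equation}
unless $kd(p/k)\leq2g+|\Sigma|$. There are only $o(k^n)$ such exceptional points, and at each of them \eqref{eq:dimW} fails by a bounded amount.

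Put $I(z)=\int_0^{G(z)}d(z,t)\,{\rm d}t$. Fix $z=u/k$ and set $m=\lfloor kG(z)\rfloor$. The function $d(z,\cdot)$ is concave and non-increasing, so
\begin{equation}\label{eq:column}
\sum_{\lambda=1}^md(z,\lambda/k)\leq kI(z)-\{kG(z)\}\,d(z,G(z))+\frac12\big(d(z,m/k)-\ell(z)\big).
\end{equation}
We sum this over $u\in kP$. By the Brunn--Minkowski inequality $\sqrt I$ is concave. It is also usc, so Lemma \ref{lem:trap} applies to $I$. Since $d$ is usc and $G$ is continuous,
\[
\limsup_kk^{-r}\sum_u\big(d(z,m/k)-\ell(z)\big)\leq\int_P\big(d(z,G(z))-\ell(z)\big)=-\int_Q|\partial_td| .
\]
We now insert \eqref{eq:dimW} and \eqref{eq:column} into \eqref{eq:wt} and apply Lemma \ref{lem:round} to each $\Phi_q$. By Lemma \ref{lem:b0} the terms of order $k^{n+1}$ cancel. We obtain
\begin{equation}\label{eq:b1}
2b_1\leq\int_{\partial P}I+(2-2g)\int_PG-\int_Q|\partial_t\Phi_0|-\sum_{q\in\Sigma}\int_Q\big(|\partial_t\Phi_q|+1-\beta(\nabla\Phi_q)\big)-2\eta,
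\end{equation}
where $\eta=\liminf_kk^{-r}\sum_u\{kG(z)\}\,d(z,G(z))\geq0$.

Consider an interior point $(z,t)$ where $\Phi_q$ and $\Psi_q$ are differentiable. Suppose first that $\partial_t\Phi_q=0$ there. Concavity and monotonicity give $\Phi_q(z,t)=\Psi_q(z)$. As $\Phi_q\leq\Psi_q$ everywhere, $\nabla\Phi_q=(\nabla\Psi_q,0)$. If instead $\partial_t\Phi_q\neq0$, then $|\partial_t\Phi_q|\geq\beta(\nabla\Phi_q)$ by the definition of $\beta$. In both cases
\[
|\partial_t\Phi_q|+1-\beta(\nabla\Phi_q)\geq1-\beta(\nabla\Psi_q),
\]
and in the second case the inequality is strict. Since $I\leq\ell G$, the inequality \eqref{eq:b1} gives $2b_1\leq\cL(G)$.

If equality holds, then $\partial_td=0$ almost everywhere, so $d=\ell$ on $Q$. Moreover $\eta=0$. As $\min\ell>0$, Lemma \ref{lem:round} applied to $G$ gives $\beta(\nabla G)=1$ almost everywhere.
\end{proof}

\subsection{Test configurations with vanishing invariant}

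\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Since $-G$ is convex, Proposition \ref{prop:b1} gives $2b_1\leq\cL(G)\leq0$. By \eqref{eq:DF}, $(X,L)$ is K-semistable.

Assume now $(a)$ and $(b)$, and let $\cX$ be normal with $\DF=0$. Then $\cX_0$ is reduced. So the class $\bar s\in\gr R$ of any non-zero $s\in R_m$ is non-zero on some $n$-dimensional component of $\cX_0$. Consequently there is $c>0$ such that
\begin{equation}\label{eq:reduced}
\dim\big(\bar s^{\,j}\cdot\gr R_k\big)\geq ck^n\qquad\text{for all $j\geq1$ and all large $k$.}
\end{equation}

\emph{Step $1$: $G$ is affine.} By Proposition \ref{prop:b1} and $(a)$, we have $G(z)=\langle\zeta,z\rangle+c'$ with $\zeta\in\Z^r$, and $b_0=\int_PG\ell$. From \eqref{eq:RR} and $\cL(G)=b_1=0$ we get
\begin{equation}\label{eq:defect}
\sum_{u\in kP}kG(u/k)\dim R_{k,u}-\wt(k)=o(k^n).
\end{equation}
Since $W_{k,u,\lambda}=0$ for $\lambda>kG(u/k)$, the left-hand side is at least $\{kc'\}\dim R_k$. Hence $\{kc'\}\to0$, and so $c'\in\Z$. We shift $\cF$ and $G$ so that $\min_PG=0$.

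For a non-zero $s$ of degree $k$, set $\gamma(s)=kG(\ini(s)/k)$. Then $\gamma(ss')=\gamma(s)+\gamma(s')$, and $\cF\leq\gamma$ on $R$. We can rewrite \eqref{eq:defect} as
\begin{equation}\label{eq:defect2}
\sum_{u\in kP}\ \sum_{\lambda\leq kG(u/k)}\dim\big(R_{k,u}/W_{k,u,\lambda}\big)=o(k^n).
\end{equation}

\emph{Step $2$: $\cF\geq0$.} The terms $\lambda=0$ of \eqref{eq:defect2} give $\dim R_k/\cF^0R_k=o(k^n)$. Suppose that $\cF(s)<0$ for some $s\in R_m$. Choose an integer $A>0$ with $\cF\leq Ak$ on $R_k$, and take $j=Ak+1$. Then $\bar s^{\,j}\cdot\gr R_k$ lies in the part of $\gr R_{jm+k}$ of negative weight. This contradicts \eqref{eq:reduced}.

Let $z_0$ be a vertex of $P$ with $G(z_0)=0$. On the non-zero elements of $R_{m,mz_0}w^{mz_0}$ we have $\cF=\gamma=0$. Thus our shift is characterized by $\min\cF=0$, and it does not depend on $\prec$.

We also obtain a bound for the $K$-linear span of $\cF^\lambda R_k$:
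\begin{equation}\label{eq:rank}
\dim_K\big(K\cdot\cF^\lambda R_k\big)\leq\#\{u\in kP\colon kG(u/k)\geq\lambda\}.
\end{equation}
Indeed, let $s=\sum h_js_j\neq0$ with $h_j\in K$ and $s_j\in\cF^\lambda R_k$. For large $m$ there is $h\in K^*$ with $hh_j\in R_{m,mz_0}$ for all $j$. Then $hw^{mz_0}s\in\cF^\lambda R_{k+m}$, whence $\lambda\leq\gamma(hw^{mz_0}s)=\gamma(s)$. The dimension of a $K$-subspace is the number of values that $\ini$ takes on it, and \eqref{eq:rank} follows.

\emph{Step $3$: $\zeta$ does not depend on $\prec$.} Fix $i$ and take $q$ as in $(b)$. The fibre $\pi^{-1}(q)$ is reduced. Its two components $B_\pm$ are toric, with polytopes $P^\pm=P\cap\{\pm(z_i-c_i)\geq0\}$. Let $N_\pm(k,\lambda)$ be the dimension of the restriction of $\cF^\lambda R_k$ to $B_\pm$.

For large $k$ and $u\in kP^\pm$, the restriction of $R_{k,u}w^u$ to $B_\pm$ is non-zero. If $W_{k,u,\lambda}=R_{k,u}$, the restriction of $\cF^\lambda R_k$ therefore contains an element of initial weight $u$. By \eqref{eq:defect2},
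\begin{equation}\label{eq:lower}
\liminf_kk^{-n}\sum_{\lambda\geq1}N_\pm(k,\lambda)\geq\int_{P^\pm}G .
\end{equation}
Choose $m$ and $\sigma_\pm\in R_m$ vanishing identically on $B_\mp$ but not on $B_\pm$. By Step 2, the space $\sigma_+\cF^\lambda R_k+\sigma_-\cF^\lambda R_k$ lies in $\cF^\lambda R_{k+m}$. Its restriction to $\pi^{-1}(q)$ has dimension $N_+(k,\lambda)+N_-(k,\lambda)$. Sections which are linearly independent on a fibre are linearly independent over $K$. Summing \eqref{eq:rank} over $\lambda$, we find
\[
\limsup_kk^{-n}\sum_{\lambda\geq1}\big(N_+(k,\lambda)+N_-(k,\lambda)\big)\leq\int_PG .
\]
So both inequalities \eqref{eq:lower} are equalities. Their left-hand sides do not involve $\prec$. Hence the values of $G$ at the barycentres of $P^+$ and $P^-$ do not depend on $\prec$, and neither does $\zeta_i$.

\emph{Step $4$: conclusion.} By Step 3 we may choose $\prec$ so that $u\prec u'$ implies $\langle\zeta,u\rangle\leq\langle\zeta,u'\rangle$. Then $\gamma$ is a shift of the filtration in the statement, and its total weight is the first sum in \eqref{eq:defect}.

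Suppose that $\cF(s)\leq\gamma(s)-1$ for some $s\in R_m$. By \eqref{eq:reduced} there are $p\geq c(k-m)^n$ sections $s_j\in R_{k-m}$ such that the $\bar s\bar s_j$ are linearly independent in $\gr R_k$. They satisfy
\[
\cF(ss_j)=\cF(s)+\cF(s_j)\leq\gamma(ss_j)-1 .
\]
Complete the $ss_j$ to a basis $(e_\nu)$ of $R_k$ adapted to $\cF$. Then $\wt(k)\leq\sum_\nu\gamma(e_\nu)-p$. For any basis, $\sum_\nu\gamma(e_\nu)$ is at most the total weight of $\gamma$. This contradicts \eqref{eq:defect}. Hence $\cF=\gamma$.
\end{proof}

\section{Entropy and energy}

\subsection{The K-energy along a ray}

Let $(X,L)$ be as in Section \ref{sec:fib}, with $\cL(1)=0$. Let $\omega\in c_1(L)$ be a K\"ahler form invariant under the compact torus of $T$. On $T\times(C\setminus\Sigma)$ we have $\omega=\ddc\psi$, where $\psi$ is the weight of an invariant metric on $L$ in the given trivialization.

Fix $\xi\in\R^r\setminus\{0\}$. Let $\Theta_s$ be the action of $({\rm e}^{s\xi_i/2})_i\in T$, and let $Z$ be the generator of this flow. The function $h=Z\psi$ extends smoothly to $X$. It is the $\xi$-component of the moment map $X\to P$. It satisfies
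\[
\Theta_s^*\omega=\omega+\ddc v_s,\quad\text{where}\quad v_s=\int_0^sh\circ\Theta_{s'}\,{\rm d}s',\qquad\text{and}\qquad Zh=|\partial h|^2_\omega .
\]
The next formula is the analogue of Donaldson's formula for the toric K-energy \cite{Don02}; see also \cite{ACGT08,Lah19}.

\begin{Proposition}\label{prop:ray}
Let $\phi\colon\R\to\R$ be smooth and convex, and put $f(z)=\phi(\langle\xi,z\rangle)$. There is a smooth geodesic ray of K\"ahler potentials $(\varphi_t)_{t\geq0}$ with $\varphi_0=0$ and
\[
\cM(\varphi_t)=\frac{n!}{V}\,t\,\cL(f)-\frac1V\int_X\log\big(1+t\phi''(h)Zh\big)\,\omega^n .
\]
If $\cL(f)=0$ and $f$ is not affine on $P$, then $\cM(\varphi_t)\sim-c\log t$ with $c>0$.
\end{Proposition}

\begin{proof}
Let $S$ be the trace of $\Ric(\omega)$. We first show that every invariant K\"ahler form in $c_1(L)$ satisfies
\begin{equation}\label{eq:fut}
n!\,\cL(f)=\int_X\big(\phi(h)S+\phi''(h)Zh\big)\,\omega^n .
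\end{equation}
For $a\in\R$, the equivariant Riemann--Roch formula \cite[Chapter 8]{BGV} gives
\[
\sum_u{\rm e}^{a\langle\xi,u\rangle/k}\dim R_{k,u}=k^n\int_X{\rm e}^{ah}\frac{\omega^n}{n!}+\frac{k^{n-1}}2\int_X{\rm e}^{ah}(S-a\Delta h)\frac{\omega^n}{n!}+O(k^{n-2}),
\]
where $\Delta$ is the trace of $\ddc$. Integrating by parts and comparing with \eqref{eq:RR}, we get \eqref{eq:fut} for exponential functions $\phi$. These span a dense subspace of $C^2$ of any compact interval, so \eqref{eq:fut} holds in general.

For $p\in X$ and $t\geq0$, the function $s\mapsto s+t\phi'(h(\Theta_sp))$ has derivative at least $1$. Its unique zero $s=s(t,p)$ is therefore smooth in $(t,p)$. Set
\[
\sigma_t(p)=\Theta_s(p),\qquad h_t=h\circ\sigma_t,\qquad U_t=(Zh)\circ\sigma_t,\qquad\varphi_t=v_s-sh_t-t\phi(h_t).
\]
The expression $v_s(p)-sa-t\phi(a)$ is stationary in $(s,a)$ at $(s(t,p),h_t(p))$. So the first derivatives of $\varphi_t$ can be computed with $s$ and $a$ frozen. This gives $\dot\varphi_t=-\phi(h_t)$ and $h+Z\varphi_t=h_t$.

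Write $\Lambda_t=1+t\phi''(h_t)U_t$. Differentiating the equation for $s$, we get
\[
\partial s=-t\phi''(h_t)\Lambda_t^{-1}\Theta_s^*\partial h,\qquad1+Zs=\Lambda_t^{-1},\qquad\dot s=-\phi'(h_t)\Lambda_t^{-1}.
\]
Here and below, pull-backs by $\Theta_s$ are taken with $s$ frozen. It follows that
\[
\omega_t:=\omega+\ddc\varphi_t=\Theta_s^*\omega-t\phi''(h_t)\Lambda_t^{-1}\,\Theta_s^*\Big(\frac{\rm i}{2\pi}\partial h\wedge\bar\partial h\Big).
\]
The eigenvalues of $\omega_t$ with respect to $\Theta_s^*\omega$ are $1,\dots,1,\Lambda_t^{-1}$. So $\omega_t$ is K\"ahler, and
\[
\omega_t^n=(1+Zs)\,\Theta_s^*\omega^n=\sigma_t^*\omega^n .
\]
The map $\sigma_t$ is a diffeomorphism, with inverse $p\mapsto\Theta_{t\phi'(h(p))}(p)$. Moreover $Zh_t=U_t/\Lambda_t$. Hence $\ddot\varphi_t=\phi'(h_t)^2Zh_t=|\partial\dot\varphi_t|^2_{\omega_t}$, which is the geodesic equation.

Since $\bar S=0$, the variational formula for $\cM$ and \eqref{eq:fut} applied to $\omega_t$ give
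\[
V\frac{\rm d}{{\rm d}t}\cM(\varphi_t)=\int_X\phi(h_t)S(\omega_t)\,\omega_t^n=n!\,\cL(f)-\int_X\frac{\phi''(h)Zh}{1+t\phi''(h)Zh}\,\omega^n .
\]
Integrating in $t$ proves the formula. The last assertion follows by dominated convergence, with $c=V^{-1}\int_{\{\phi''(h)>0\}}\omega^n$, because $Zh>0$ almost everywhere.
\end{proof}

\subsection{A rational surface}

\begin{Theorem}\label{thm:surface}
There is a K-semistable smooth polarized rational surface with a smooth geodesic ray along which $\cM\to-\infty$.
\end{Theorem}

\begin{proof}
Take $r=1$, $P=[-7,7]$ and $C=\PP^1$. For an interval $J\subset(-7,7)$ with integral endpoints, let $\Psi_J$ vanish at $7$ and have slope $1$ to the left of $J$, slope $1/2$ on $J$, and slope $0$ to the right of $J$. The normal fan has consecutive rays $(1,0)$, $(1,1)$, $(1,2)$, $(0,1)$, $(-1,0)$, so $\Psi_J$ is regular.

We use $2$ copies of $\Psi_{[-1,1]}$, $18$ copies of $\Psi_{[4,6]}$, and the images of these $20$ functions under $x\mapsto-x$. Their sum $\ell$ is even and concave. Adding a rational constant to one of them, we arrange that $\ell(\pm7)=6$. Then $\ell>0$.

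By \eqref{eq:L}, $\rho=0$ for $|x|<1$, $\rho=-7$ for $4<|x|<6$, and $\rho=2$ elsewhere. Thus $\rho=F''$, where
\[
F(x)=(|x|-1)_+^2-\tfrac92(|x|-4)_+^2+\tfrac92(|x|-6)_+^2 .
\]
We have $F(\pm7)=0$ and $F'(\pm7)=\mp6$. Integrating by parts, $\cL(f)=\int_PFf''$ for every continuous convex $f$.

The function $F$ is concave on $[4,6]$, with $F(4)=9$ and $F(6)=7$, and it decreases on $[6,7]$. So $F\geq0$, and $(X,L)$ is K-semistable by Theorem \ref{thm:criterion}. On the other hand, $\cL(f)=0$ whenever $f''$ is supported in $[-1,1]$. We conclude by Proposition \ref{prop:ray}.
\end{proof}

\subsection{A strip with irrational direction}

From now on $r=2$, $P=[-7,7]\times[-1,1]$ and $z=(x,y)$. We write $\check f(z)=f(-z)$, and call $f$ \emph{even} if $\check f=f$. Put $P_+=P\cap\{x\geq1\}$. We identify linear functionals with signed measures.

We start from a model with a vertical strip. Set
\[
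F(x)=\tfrac1{12}(|x|-1)_+^2-\tfrac13(|x|-4)_+^2,\qquad H_0(y)=\tfrac12(1-y^2)_+ .
\]
Then $F>0$ for $1<|x|<7$, $F(\pm7)=0$ and $F'(\pm7)=\mp1$. The functional $\int_P(Ff_{xx}+H_0f_{yy})$ has boundary density $1$ and interior density
\begin{equation}\label{eq:rho0}
\rho_0=F''-1=-\tfrac23-\tfrac16\big(\id_{\{x<1\}}+\id_{\{x>-1\}}\big)-\tfrac23\big(\id_{\{x>4\}}+\id_{\{x<-4\}}\big).
\end{equation}

We now tilt the strip. Let $N$ be a large integer, and let $\kappa\in(0,2/N)$ be the smaller root of the polynomial $\varkappa^2-N\varkappa+1$. It is irrational. Put $\tau=x-\kappa y$. We call the level segments of $\tau$ \emph{slices}. Set
\[
(m_0,m_1,m_2)=\Big(0,\frac1N,\frac1{N+1}\Big),\qquad(A_0,A_1,A_2)=\Big(\frac23,\frac2{3N^3},-\frac{2(N+2)^2}{3(N+1)^3}\Big).
\]
Fix an even $C^1$ function $H$ supported in $[-\frac12,\frac12]$, with $\int H=1$, such that $H''$ is a step function with rational values and rational jump points. For $e=1,2$ let $H_e=A_eH$. Then $\int H_e=A_e$ for $e=0,1,2$. Define
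\[
\rho_N=\sum_{e=1}^2H_e''(y-m_ex),\qquad\cS=\sum_{e=0}^2H_e''(y-m_ex)\,{\rm d}x\,{\rm d}y .
\]
The function $\rho_N$ is even and $|\rho_N|\leq C/N$. The measure $\cS$ is the length measure on the two horizontal sides of $P$ plus the density $\rho_N-1$.

For $|\tau|\leq2$ and $f$ continuous and convex, let $f_\tau(y)=f(\tau+\kappa y,y)$. Integrating by parts on each slice, we find
\begin{equation}\label{eq:slices}
\cS_*(f):=\int_{\{|\tau|\leq2\}}f\,{\rm d}\cS=\int_{-2}^2\cS_\tau(f)\,{\rm d}\tau,\qquad\cS_\tau(f)=\int_{-1}^1K_\tau f_\tau'',
\end{equation}
where, for large $N$,
\[
K_\tau(y)=\sum_{e=0}^2\frac{H_e\big((1-m_e\kappa)y-m_e\tau\big)}{(1-m_e\kappa)^2}\geq\frac12H_0(y).
\]
Thus $\cS_*(f)\geq0$, with equality exactly when $f$ is affine on every slice with $|\tau|\leq2$.

The numbers $A_1$ and $A_2$ were chosen for the following reason.

\begin{Lemma}\label{lem:rational}
The integrals of $1$, $x$ and $y$ against $\cS$ over $\{x\geq0,\ \tau\leq2\}$ are rational.
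\end{Lemma}

\begin{proof}
In the $e$-th term of $\cS$ we use the coordinates $x$ and $s=y-m_ex$. The region becomes $0\leq x\leq(2+\kappa s)/(1-m_e\kappa)$. Put $\nu_e=\kappa/(1-m_e\kappa)$. Integrating in $x$, and then twice by parts in $s$, we find that the three integrals are
\[
0,\qquad\sum_eA_e\nu_e^2=\kappa\Pi'(\kappa)-\Pi(\kappa),\qquad\sum_eA_e\big(2\nu_e+m_e\nu_e^2\big)=\Pi'(\kappa),
\]
where $\Pi(\varkappa)=\sum_eA_e\varkappa^2/(1-m_e\varkappa)$. The residues of $\Pi$ at $N$ and $N+1$ are $-\frac23$ and $\frac23(N+2)^2$. Hence
\[
\Pi(\varkappa)-\frac23\,\frac{(\varkappa^2-N\varkappa+1)^2}{(\varkappa-N)(\varkappa-N-1)}
\]
has no finite pole and is $O(\varkappa)$ at infinity. So it equals $a\varkappa+a'$ with $a,a'\in\Q$. The fraction vanishes to second order at $\kappa$. Therefore $\Pi'(\kappa)=a$ and $\kappa\Pi'(\kappa)-\Pi(\kappa)=-a'$.
\end{proof}

Given $\vep>0$, we consider even functions $\ell$, $\rho$ on $P$ which satisfy
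\begin{equation}\label{eq:close}
\begin{aligned}
&\rho=\rho_N-1&&\text{on }\{|x|<1\},\\
&|\rho-\rho_0|\leq\vep+3\cdot\id_{\{|x|\geq7-\vep\}}&&\text{on }P,\\
&|\ell-1|\leq\vep(|x|-1)_+&&\text{on }\partial P,
\end{aligned}
\end{equation}
the first two conditions being understood almost everywhere. Let $\cL(f)=\int_{\partial P}f\ell+\int_Pf\rho$. The measure $\cL-\cS_*$ vanishes on $\{|x|\leq1\}$. If $\cL_+$ denotes its restriction to $P_+$, then
\begin{equation}\label{eq:split}
\cL(f)=\cS_*(f)+\cL_+(f)+\cL_+(\check f).
\end{equation}

\begin{Proposition}\label{prop:positive}
There is $\vep>0$ with the following property. Let $N\geq1/\vep$, let $\ell$, $\rho$ be even and satisfy \eqref{eq:close}, and assume that $\cL_+$ vanishes on affine functions. Then:
\begin{itemize}
\item[$(i)$] $\cL(f)\geq0$ for every continuous convex $f$, with equality if and only if $f$ is affine on $P_+$, on $-P_+$, and on every slice with $|\tau|\leq2$;
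\item[$(ii)$] condition $(a)$ of Theorem {\rm\ref{thm:criterion}} holds.
\end{itemize}
\end{Proposition}

\begin{proof}
The constants $C$ below do not depend on $\vep$ or $N$. For the untilted model, the counterpart of $\cL_+$ is
\begin{align}
\cL_+^0(f)&=\frac16\int_{\{1\leq x\leq2\}}f+\int_{\{x\geq2\}}\rho_0f+\int_{\partial P\cap\{x\geq2\}}f\label{eq:L0a}\\
&=\int_{P_+}Ff_{xx}+\int_{\{x\geq2\}}H_0f_{yy}\geq0 .\label{eq:L0b}
\end{align}
The functionals $\cS_*$, $\cL_+$ and $\cL_+^0$ vanish on affine functions. To compare them, we may therefore assume that $f\geq0$ on $P$ and $f(4,0)=0$. Set
\[
\|f\|_0=\int_{P_+}f+\int_{\partial P\cap\{x\geq2\}}f,\qquad\|f\|_1=\int_{P_+}f+\int_{\partial P\cap P_+}(x-1)f .
\]

\emph{Step $1$: $\|f\|_0\leq C\cL_+^0(f)$.} Otherwise there are normalized convex $f_j$ with $\|f_j\|_0=1$ and $\cL_+^0(f_j)\to0$. A subsequence converges locally uniformly in the interior of $P_+$ to a convex function $f$. By \eqref{eq:L0b}, $f_{xx}=0$, and $f_{yy}=0$ for $x>2$. So $f$ is a combination of $1$, $x$, $y$ and $xy$. Being convex and normalized, it vanishes.

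For $0<\delta<1$, convexity in $y$ and in $x$ gives, for any convex $f\geq0$,
\begin{equation}\label{eq:layers}
\int_{\{x\geq2,\ |y|\geq1-\delta\}}f+\int_{\{x\geq7-\delta\}}f\leq C\delta\|f\|_0 .
\end{equation}
Hence $\int_{\{x\geq2\}}f_j\to0$. Now \eqref{eq:L0a} gives $\liminf\cL_+^0(f_j)\geq\frac16$, a contradiction.

\emph{Step $2$: $\|f\|_1\leq C(\|f\|_0+\cS_*(f))$.} Let $1\leq x\leq\frac32$, and consider the slice through $(x,1)$. Let $\bar f_\tau$ be the affine function which agrees with $f_\tau$ at $\pm1$. The difference $\bar f_\tau-f_\tau$ is concave and vanishes at $\pm1$, so
\[
\max(\bar f_\tau-f_\tau)\leq\int_{-1}^1(\bar f_\tau-f_\tau)=\int_{-1}^1H_0f_\tau''\leq2\cS_\tau(f).
\]
For $y\geq0$ we have $\bar f_\tau(y)\geq\frac12f(x,1)$, and thus $f(x,1)\leq2f_\tau(y)+4\cS_\tau(f)$. The part $2-x\leq y\leq1$ of the slice lies in $P_+$. Integrating over these $y$, and then over $x$, we get
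\[
\int_1^{3/2}(x-1)f(x,1)\,{\rm d}x\leq2\int_{P_+}f+2\cS_*(f).
\]
By convexity, $f(\cdot,1)$ is bounded on $[\frac32,2]$ by the sum of its means on $[\frac54,\frac32]$ and on $[2,3]$. The side $y=-1$ is treated in the same way. This proves the claim.

\emph{Step $3$: comparison.} The measure $\cL_+-\cL_+^0$ on $P_+$ is the sum of:
\begin{itemize}
\item the boundary density $\ell-1$;
\item the interior density $\rho-\rho_0-\rho_N\id_{\{\tau\leq2\}}$;
\item the measure $\big(\id_{\{x\leq2\}}-\id_{\{\tau\leq2\}}\big)H_0''(y)\,{\rm d}x\,{\rm d}y$.
\end{itemize}
The last one has total variation $O(\kappa)$. It is supported in $\{|x-2|\leq\kappa\}$, where $f\leq C\|f\|_1$ by convexity. Using \eqref{eq:close} and \eqref{eq:layers} for the other two, we obtain $|\cL_+(f)-\cL_+^0(f)|\leq C\vep\|f\|_1$. By Steps 1 and 2, for $\vep$ small,
\[
\cL_+(f)\geq\tfrac12\cL_+^0(f)-\tfrac14\cS_*(f).
\]
This holds for every continuous convex $f$. Applying it to $f$ and $\check f$ in \eqref{eq:split} gives
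\[
\cL(f)\geq\tfrac12\big(\cS_*(f)+\cL_+^0(f)+\cL_+^0(\check f)\big)\geq0 .
\]
If $\cL(f)=0$, then $f$ is affine on $\pm P_+$ by Step 1, and on the slices by \eqref{eq:slices}. The converse follows from \eqref{eq:split}. This proves $(i)$.

Finally, let $\cL(f)=0$ and $\nabla f\in\Z^2$ almost everywhere. Locally in the interior of $P$, the function $f$ is a maximum of finitely many affine functions with integral gradients. If $f$ is not affine, it has a corner along a segment of rational direction. By $(i)$ this segment lies in $\{|x|\leq1\}$. Since $\kappa$ is irrational, it crosses some slice transversally, and $f$ is not affine on that slice. This contradicts $(i)$.
\end{proof}

\subsection{A K-stable threefold}

It remains to realize such a functional on a smooth fibration. We call a function $\alpha=\pm x+jy+c$, with $j\in\Z$ and $c\in\Q$, \emph{admissible} if it vanishes at no vertex of $P$.

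\begin{Lemma}\label{lem:fibre}
Let $\alpha$ be admissible, let $b\geq1$ be an integer and let $\delta>0$. There is a regular function $\Psi_{\alpha,b}$ which equals $b^{-1}\min(0,\alpha)$ on $\{|x|\leq7-\delta\}$ and differs from it by at most $\delta$ on $P$. In particular,
\[
1-\beta(\nabla\Psi_{\alpha,b})=(1-1/b)\,\id_{\{\alpha<0\}}\qquad\text{on }\{|x|<7-\delta\}.
\]
\end{Lemma}

\begin{proof}
The normal fan of the polyhedron of $b^{-1}\min(0,\alpha)$ is simplicial. Consider a face which is not contained in $\{|x|=7\}$. Its normal cone is generated by some of the vectors $(0,0,1)$, $(\pm1,j,b)$ and one of $(0,\pm1,0)$. These three vectors form a basis of $\Z^3$, so the cone is smooth.

A simplicial fan becomes smooth after finitely many star subdivisions, each at a lattice vector in the relative interior of a non-smooth cone \cite[Section 11.1]{CLS}. The cones contained in $\R^2\times\{0\}$ are smooth, so these vectors have positive last coordinate. Each subdivision is realized by cutting off an arbitrarily thin neighbourhood of the corresponding compact face by a rational plane. This replaces the function by its minimum with an affine function, and leaves $P$ unchanged. All the faces that are cut off lie arbitrarily close to $\{|x|=7\}$.
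\end{proof}

We say that a pair $(\ell,\rho)$ is \emph{realizable} if
\begin{equation}\label{eq:real}
\ell=c+\sum_jc_j\big(\Psi_j+\check\Psi_j\big),\qquad\rho=-c_0-\sum_jc_j\big(2-\beta(\nabla\Psi_j)-\beta(\nabla\check\Psi_j)\big)
\end{equation}
for finitely many regular functions $\Psi_j$, a rational number $c$, and positive rational numbers $c_0$, $c_j$.

\begin{Proposition}\label{prop:realize}
For every $\vep>0$ there are $N\geq1/\vep$ and a realizable pair satisfying \eqref{eq:close} such that $\cL_+$ vanishes on affine functions. Moreover, $\min(0,5-x)$ and $\min(0,-y)$ occur among the $\Psi_j$.
\end{Proposition}

\begin{proof}
We take $N$ large and then an integer $b$ large, and we always use Lemma \ref{lem:fibre} with $\delta=1/b$. A quantity is called \emph{small} if it tends to $0$ when first $b\to\infty$ and then $N\to\infty$.

\emph{Step $1$: the conditions \eqref{eq:close}.} The even step function $\rho_N$ has a bounded number of jumps, each of size $O(1/N)$. They lie along lines $x=Ny+{\rm const}$ and $x=(N+1)y+{\rm const}$ which do not meet the horizontal sides of $P$. Together with \eqref{eq:rho0}, this gives
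\[
\rho_0+\rho_N=-c_0-\sum_jc_j'\big(\id_{\{\alpha_j<0\}}+\id_{\{\check\alpha_j<0\}}\big).
\]
Here the $\alpha_j$ are admissible, the coefficients are positive and rational, $c_0=\frac23+O(1/N)$, and $\sum c_j'=\frac56+O(1/N)$.

In \eqref{eq:real} we take $\Psi_j=\Psi_{\alpha_j,b}$ and $c_j=c_j'/(1-1/b)$. We also add the regular functions $\min(0,5-x)$ and $\min(0,-y)$ with coefficient $1/b$; they do not affect $\rho$. Then $\rho=\rho_0+\rho_N$ on $\{|x|<7-1/b\}$, and $\ell-c$ is uniformly small.

The function $\ell(\cdot,1)$ has Lipschitz constant $O(1/b)$ on $[-6,6]$, and it is affine on $[-1,1]$. We cancel its slope on $[-1,1]$ by adding $\Psi_{\alpha,1}$, where $\alpha=\pm x+8y$, with a rational coefficient $O(1/b)$. This is possible because $\Psi_{\alpha,1}+\check\Psi_{\alpha,1}=-8\mp x$ on that segment. It does not change $\rho$ on $\{|x|<7-1/b\}$. We then choose $c$ so that $\ell=1$ on $[-1,1]\times\{1\}$, and hence on $[-1,1]\times\{-1\}$ by symmetry.

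Since $c_0+2\sum c_j$ is close to $\frac73$, both $\rho$ and $\rho_0$ take values in $[-3,0]$. So \eqref{eq:close} holds with a small number in place of $\vep$.

\emph{Step $2$: the moments.} Let $\mathbf m=(\cL_+(1),\cL_+(x),\cL_+(y))$. We have
\[
\cL_+(f)=\int_{\{x\geq0\}}f\,{\rm d}\cL-\int_{\{x\geq0,\ \tau\leq2\}}f\,{\rm d}\cS .
\]
By Lemma \ref{lem:rational}, $\mathbf m\in\Q^3$. It is small, because $\cL_+^0$ vanishes on affine functions and $\cL_+-\cL_+^0$ has small total variation.

Let $\alpha^1=x-4$, $\alpha^2=x-5$, $\alpha^3=x-5-y$, and let $\Omega_i=P\cap\{\alpha^i>0\}$. The barycentres of the $\Omega_i$ are not collinear. So the vectors $\mathbf v_i=\int_{\Omega_i}(1,x,y)$ form a basis of $\R^3$.

Suppose that we add $\Psi_{\pm\alpha^i,b}$ to \eqref{eq:real} with coefficient $a\geq0$. On $\{|x|\leq3\}$ this changes $\ell$ and $\rho$ only by constants. We cancel these constants by changing $c$ and $c_0$ by $O(a)$. The net effect on $\mathbf m$ is to add $a\mathbf v_i^\pm$, where $\mathbf v_i^\pm\in\Q^3$ and $\mathbf v_i^\pm\to\pm\mathbf v_i$ as $b\to\infty$.

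For large $b$, the convex hull of these six rational vectors contains a fixed ball around the origin. Hence $-\mathbf m$ is a combination of them with non-negative rational coefficients of size $O(|\mathbf m|)$. We perform the corresponding modifications. Then $\mathbf m=0$, the number $c_0$ is still positive, and \eqref{eq:close} still holds with a small number in place of $\vep$.
\end{proof}

\begin{Theorem}\label{thm:threefold}
There is a K-stable smooth polarized threefold with no non-zero holomorphic vector field, and with a smooth geodesic ray along which $\cM(\varphi_t)\sim-c\log t$, $c>0$.
\end{Theorem}

\begin{proof}
Fix $\vep<1/6$ as in Proposition \ref{prop:positive}, and let $(\ell,\rho)$ be given by Proposition \ref{prop:realize}. The concave function $\ell$ is positive on $\partial P$, hence on $P$.

Choose a positive integer $D$ such that $Dc_0/4$ and all $Dc_j$ are integers. Let $C$ be a curve of genus $g=1+Dc_0/2$ with a fixed-point-free involution $\iota$. It exists because $g\geq3$ is odd. For each $j$ we choose $Dc_j$ orbits $\{q,\iota q\}$ and put $\Psi_q=\Psi_j$ and $\Psi_{\iota q}=\check\Psi_j$. On one more orbit we put the constant $Dc/2$. All the orbits are taken distinct.

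The resulting smooth fibration $(X,L)$ has functional $D\cL$. By Proposition \ref{prop:positive} it satisfies all the hypotheses of Theorem \ref{thm:criterion}. The map $(w,q)\mapsto(w^{-1},\iota q)$ extends to a fixed-point-free involution of $(X,L)$, again denoted by $\iota$. We show that the quotient $(X',L')$ has the required properties.

\emph{K-stability.} Let $\cX'$ be a normal ample test configuration for $(X',L')$. Its normalization $\cX$ in the function field of $X\times\C$ is an $\iota$-invariant normal ample test configuration for $(X,L)$. The double cover $\cX\to\cX'$ is \'etale away from the central fibre. So $K_{\bar\cX'}+\cX'_{0,\rm red}$ pulls back to $K_{\bar\cX}+\cX_{0,\rm red}$, and by Section \ref{sec:tc}
\[
\DF(\cX')\geq M^{\rm NA}(\cX')=M^{\rm NA}(\cX)\geq0 .
\]
If $\DF(\cX')=0$, then a normalized base change of $\cX$ has $\DF=0$. By Theorem \ref{thm:criterion} its filtration is a shift of that of some $\zeta\in\Z^2$. Invariance under $\iota$ gives $\zeta=-\zeta$. So this base change is trivial, and so is its finite quotient $\cX'$.

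\emph{Vector fields.} Since $g\geq2$, every holomorphic vector field on $X$ is tangent to the fibres of $\pi$. It has a zero, so it lifts to $L$. On the generic fibre it is an element of $K\otimes(\mathfrak{sl}_2\oplus\mathfrak{sl}_2)$. We decompose it into $T$-weight vectors.

Suppose that there is a non-zero vector field of weight $\pm e_i$. By the representation theory of $\mathfrak{sl}_2$, its $j$-th power injects $R_{k,u}$ into $R_{k,u\pm je_i}$ whenever both weights lie in $kP$. Hence $\pm\partial_i\ell\geq0$ on $P$. As $\ell$ is even, it does not depend on $z_i$. This is impossible, since $\ell$ is a sum of concave functions, one of which has a corner in the variable $z_i$.

A vector field $\sum h_iw_i\partial_{w_i}$ of weight zero, with $h_i\in K$, acts on $R_{k,u}$ as multiplication by $kh_0+\sum h_iu_i$ for some $h_0\in K$. Since $R_{k,u}$ is finite-dimensional, these functions are constant, and so are the $h_i$. Therefore $H^0(X,TX)={\rm Lie}(T)$. The involution acts on this space by $-1$, so $H^0(X',TX')=0$.

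\emph{The ray.} Let $\xi=(1,-\kappa)$. Let $\phi$ be a smooth even convex function such that $\phi''\not\equiv0$ is supported in $[-\frac12,\frac12]$. The function $f=\phi(x-\kappa y)$ is affine on $\pm P_+$ and constant on the slices. So $\cL(f)=0$ by Proposition \ref{prop:positive}.

We apply Proposition \ref{prop:ray} with a metric on $L$ which is also $\iota$-invariant. Then $h\circ\iota=-h$ and $\iota\circ\Theta_s=\Theta_{-s}\circ\iota$, so the potentials $\varphi_t$ are $\iota$-invariant. They descend to a smooth geodesic ray on $X'$ with the same K-energy.
\end{proof}

\subsection{Stability of the entropy}

Following \cite{DTT24}, let $\Ent(X,\theta)$ be the set of $\theta$-psh functions whose non-pluripolar Monge--Amp\`ere measure has positive mass and finite entropy. It is asked there whether $\Ent(X,\theta)\subset\Ent(X,\theta+\vep\omega)$ for $\vep>0$. A convex function which is affine along a family of segments shows that the answer is negative, even for $\theta=\omega$. Much finer examples of this type are known for the real Monge--Amp\`ere equation \cite{Moo16}.

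\begin{Example}\label{ex:entropy}
On $X=\PP^1\times\PP^1$ put $s_i=\log|w_i|^2$. Let $\omega=\ddc\psi_0$, where $\psi_0=\sum_i\log({\rm e}^{s_i}+2+{\rm e}^{-s_i})$. Let $a\colon\R\to\R$ be the $C^1$ function which vanishes on $(-\infty,0]$ and has $a''=\id_{[0,1]}$. The function
\[
\psi=\sqrt{s_1^2+a(s_2)^2}
\]
is convex, and $\psi\leq\psi_0$. So $\varphi=\psi-\psi_0$ extends to an $\omega$-psh function on $X$. Its non-pluripolar Monge--Amp\`ere measure is, up to a constant, the torus-invariant lift of the real Monge--Amp\`ere measure of $\psi$.

The function $\psi$ is locally $C^{1,1}$ off the half-line $\{s_1=0,\ s_2\leq0\}$. The subgradient image of this half-line is a segment, which has measure zero. Thus the real Monge--Amp\`ere measure has density $\varrho=a^3a''/\psi^4$, supported in $\{0\leq s_2\leq1\}$.

There $a=s_2^2/2$ and $\int\varrho^p\,{\rm d}s_1=c_pa^{1-p}$. So $\varrho\in L^p$ for $1\leq p<3/2$. Also $\int|s_1|\varrho<+\infty$, and $-\log\det D^2\psi_0\leq|s_1|+|s_2|+C$. It follows that $\varphi\in\Ent(X,\omega)$.

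On $\{s_2<0\}$, however, $\omega_\varphi=\ddc|s_1|$. The measure $(\omega_\varphi+\vep\omega)^2\geq2\vep\,\omega_\varphi\wedge\omega$ therefore charges the real hypersurface $\{|w_1|=1\}$. It is not absolutely continuous, and $\varphi\notin\Ent(X,\omega+\vep\omega)$ for every $\vep>0$.
\end{Example}

\end{document}
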